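# THE RANK PROBLEM FOR CLOSED HYPERBOLIC MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that for every sufficiently large even $n$ there is a closed hyperbolic $n$-manifold $M$ such that no algorithm computes the minimal number of generators of the fundamental group of a given finite cover of $M$.

## 1. Introduction

The *rank* $\operatorname{rk}(G)$ of a group $G$ is the least cardinality of a generating set. In their work on Kleinian groups I. Kapovich and R. Weidmann obtained the following:

**Theorem [11].** *There is an algorithm which computes, from a finite presentation, the rank of any torsion-free word-hyperbolic group that acts properly discontinuously by isometries on $\mathbb H^3$.*

In particular, the rank of the fundamental group of a closed hyperbolic 3-manifold is computable. The proof depends on the tameness theorem, which is special to dimension three. To our knowledge the corresponding problem has remained open in every dimension $n\ge4$, and also for the class of all closed hyperbolic manifolds.

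We will prove that in high dimensions the problem is unsolvable, even for the finite covers of a single manifold:

**Theorem 1.** *There is an integer $n_0$ such that for every $n\ge n_0$ some cocompact lattice $G\le \operatorname{Isom}(\mathbb H^n)$ has the following properties.*

1. *No algorithm computes the rank of a finite index subgroup $H\le G$ from a finite generating set of $H$. Moreover, no algorithm computes $\operatorname{rk}(H)$ up to a bounded additive error.*
2. *If $n$ is even, then $G$ is torsion-free, so that $\mathbb H^n/G$ is a closed hyperbolic manifold.*

The number $n_0$ given by our argument is large, and the problem remains open for $4\le n<n_0$. We do not claim that the manifolds are orientable.

Upper bounds for the rank can be found by enumerating generating tuples, and lower bounds by enumerating finite quotients. If the two searches always came within a fixed constant of each other, we could approximate the rank. Hence Theorem 1 implies:

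**Corollary 2.** *As $H$ ranges over the finite index subgroups of $G$, the difference between $\operatorname{rk}(H)$ and the largest rank of a finite quotient of $H$ is unbounded.*

G. Baumslag, C. F. Miller and H. Short [3] proved that the rank problem is unsolvable for word-hyperbolic groups. They used the construction of E. Rips [16], which encodes an arbitrary finite presentation in a small cancellation group. That construction requires the freedom to choose relators, and such freedom is not available in a lattice.

Our argument has two steps. First we carry out a Rips construction among the lattices of one fixed Bourdon building. By a theorem of F. Haglund [8] it follows that rank is uncomputable for the finite index subgroups of a certain Coxeter group $W$. Then we realize $W$ as a reflection subgroup of a lattice in $\operatorname{Isom}(\mathbb H^n)$, in such a way that the rank of a subgroup of $W$ can be read off from the ranks of finite index subgroups of the lattice.

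The lattice is obtained by cutting an arithmetic manifold along hypersurfaces and reflecting, as in the work of R. Charney and M. Davis [7] and I. Agol [1]. The use of congruences to control such hypersurfaces goes back to J. Millson [14]. The main difficulty is that the lattice needs many generators besides those of $W$, and we cannot count them. We make their number negligible by constructing an algebraic fibration of the cut-open manifold which vanishes on a prescribed part of the boundary. For cusped manifolds, fibrations vanishing on some cusps were found by G. Italiano, B. Martelli and M. Migliorini [10]. Ours comes from the fibering theorem of D. Kielak [12] and from a homomorphism to a right-angled Coxeter group of the kind used in [9] and [4].

## 2. Preliminaries

For $p\ge6$ and $q\ge2$ there is a unique simply connected polygonal complex $I_{p,q}$ whose 2-cells are $p$-gons and whose vertex links are complete bipartite graphs $K_{q,q}$ [5, Proposition 2.2.1].

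**Theorem 3** (Haglund [8, Theorem 1.1]). *Any two uniform lattices in $\operatorname{Aut}(I_{p,q})$, where $p\ge 6$, have isomorphic subgroups of finite index.*

We need Kielak's theorem for several subgroups at once.

**Lemma 4.** *Let $\kappa$ be a homomorphism from a finitely generated group $V$ to a finitely generated right-angled Coxeter group. Let $\mathcal A$ be a nonempty finite union of conjugacy classes of subgroups of $V$. Suppose that each $A\in\mathcal A$ is the fundamental group of a closed hyperbolic manifold of dimension at least 3 and that $\kappa|_A$ is injective.*

*Then there are a finite index subgroup $V_1\le V$ containing $\ker\kappa$ and an epimorphism $\psi:V_1\to\mathbb Z$ vanishing on $\ker\kappa$ such that, for every $A\in\mathcal A$, the restriction of $\psi$ to $A\cap V_1$ is nonzero and has finitely generated kernel.*

*Proof.* By [2] the group $\kappa(V)$ has a finite index subgroup $P$ which is RFRS. Theorem 5.2 of [12] yields the following. If $C_*$ is a finite complex of finitely generated free $\mathbb QP$-modules whose $L^2$-Betti numbers vanish in degrees $\le1$, then there are a finite index subgroup $P_1\le P$ and an epimorphism $\psi:P_1\to\mathbb Z$ with
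$$H_i\big(\widehat{\mathbb QP_1}^{\pm\psi}\otimes_{\mathbb QP_1}C_*\big)=0\qquad(i\le1).$$
Here the hat denotes the Novikov ring.

The groups $\kappa(A)\cap P$ fall into finitely many $P$-conjugacy classes. Induce a finite free resolution of $\mathbb Q$ from a representative of each class, and let $C_*$ be the direct sum. The hypothesis holds because the $L^2$-Betti numbers of a closed hyperbolic manifold vanish outside the middle dimension [13].

Decompose $C_*$ over double cosets. We see that every group $A'=\kappa(A)\cap P_1$ has vanishing homology in degrees $\le1$ with coefficients in $\widehat{\mathbb QP_1}^{\pm\psi}$. The same is then true for the direct summand $\widehat{\mathbb QA'}^{\pm\psi}$. Vanishing in degree 0 gives $\psi|_{A'}\ne0$. By Sikorav's theorem (see [12, Section 3]), vanishing in degree 1 for both signs means that $\ker\psi|_{A'}$ is finitely generated. Put $V_1=\kappa^{-1}(P_1)$. $\square$

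**Convention 5** (Constants). Fix a power $m$ of 2, large enough for the count in Section 6. Put
$$d=m^2/4,\qquad c=\cos(\pi/m),\qquad n_0=2d+2,$$
and fix $n\ge n_0$. Two indices are *opposite* if one lies in $\{1,\dots,d\}$ and the other in $\{d+1,\dots,2d\}$. Let
$$W=\langle s_1,\dots,s_{2d}\mid s_i^2=1,\ (s_is_j)^m=1\text{ for opposite }i,j\rangle .$$
Its Davis complex is $I_{2m,d}$.

Fix a prime $p_0>2md^2+1$. Let $K=\mathbb Q(c,\cos(2\pi/p_0))$, with ring of integers $\mathcal O$. The order of a residue field of $\mathcal O$ is $0$ or $\pm1$ modulo $p_0$. Thus *every residue field has more than $2md^2$ elements.*

For $\tau\in K$ define a symmetric form on $K^{n+1}$, with basis $e_1,\dots,e_{n+1}$, as follows. Put $\langle e_i,e_i\rangle=1$. For distinct $i,j\le2d$ put $\langle e_i,e_j\rangle=-c$ if they are opposite and $\langle e_i,e_j\rangle=-\tau$ otherwise. All other products are zero. The eigenvalues of the Gram matrix are $1$, $1+\tau$ and the two simple eigenvalues $1-(d-1)\tau\pm dc$.

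Since $d(1-c)<\pi^2/8<2$, weak approximation gives $\tau\in K$ with
$$1<\tau<\frac{1+dc}{d-1}$$
whose images under all other embeddings of $K$ are slightly larger than $-1$. The form then has signature $(n,1)$ and is positive definite at the other real places. In particular it is anisotropic over $K$.

Let $\mathbb H^n$ be the sheet of the hyperboloid containing a positive multiple of $o=-(e_1+\dots+e_{2d})$. The isometries of $\Lambda=\mathcal O^{n+1}$ that preserve $\mathbb H^n$ form a cocompact lattice $\Gamma$.

A hyperplane of $\mathbb H^n$ is *rational* if it equals $h^\perp$ for some $h\in\Lambda$ of positive norm. Intersections of rational hyperplanes have cocompact stabilizers in $\Gamma$. By anisotropy, disjoint rational hyperplanes have disjoint spheres at infinity. Since a fractional ideal has only finitely many elements satisfying a given bound at every real place, we also have:

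$(*)$ *Only finitely many $h\in\Lambda$ of a given norm have $h^\perp$ meeting a given compact set. If $h,h'\in\Lambda$ have given norms and $h^\perp,h'^\perp$ are within a given distance, then $\langle h,h'\rangle$ takes only finitely many values.*

Let $\Lambda^*$ be the dual lattice. Choose an integer $N$ so divisible that the following hold for all primes $\mathfrak l$ of $\mathcal O$.

- If $\mathfrak l\nmid N$, then $\mathfrak l\nmid 2$, and $\Lambda$ and the planes $\mathcal Oe_i+\mathcal Oe_j$, for opposite $i,j$, are unimodular at $\mathfrak l$.
- If $\mathfrak l\mid N$, then $N\Lambda^*_{\mathfrak l}\subseteq4\mathfrak l\Lambda_{\mathfrak l}$, and every isometry $g$ with $(g-1)\Lambda_{\mathfrak l}\subseteq N\Lambda^*_{\mathfrak l}$ has determinant and spinor norm 1.

**Definition 6** (Walls). For opposite $i,j$ consider the $2m$ roots
$$\pm\frac{\sin((l+1)\pi/m)\,e_i+\sin(l\pi/m)\,e_j}{\sin(\pi/m)}\in\Lambda,\qquad 0\le l<m.$$
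We call this dihedral root system a *pencil*. Let $S$ be the union of the pencils, so that $|S|\le2md^2$.

Let $\mathfrak p\nmid N$ be a prime. Write $x\equiv y$ if $\langle x-y,\Lambda\rangle\subseteq N\mathfrak p$. The elements $\gamma\in\Gamma$ with $\gamma x\equiv x$ for all $x\in\Lambda$ form a torsion-free finite index subgroup $\Gamma(\mathfrak p)$.

A *wall of class $e\in S$* is a hyperplane $v^\perp$, where $v\in\Lambda$, $\langle v,v\rangle=1$ and $v\equiv e$. It is *main* if $e=\pm e_i$ for some $i$, and *auxiliary* otherwise. The walls form a locally finite $\Gamma(\mathfrak p)$-invariant family. The closures of its complementary regions are called *chambers*.

**Lemma 7.** *For all but finitely many $\mathfrak p$ the following hold.*

1. *If $v\equiv e$ and $v'\equiv e'$ define walls that meet, then $\langle v,v'\rangle=\langle e,e'\rangle$. In particular, the class of a wall is well-defined up to sign, and distinct walls of the same class are disjoint.*
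2. *If several walls pass through a point, they contain a common subspace of codimension two. Consecutive ones make an angle $\pi/m'$, where $m'$ is an even divisor of $m$.*
3. *Some chamber $X$ has facets $F_1,\dots,F_{2d}$ with inward normals $e_1,\dots,e_{2d}$, and $F_i\cap F_j\neq\emptyset$ for opposite $i,j$.*

*Proof.* The difference $\langle v,v'\rangle-\langle e,e'\rangle$ lies in $N\mathfrak p$. By $(*)$ it also lies in a finite set independent of $\mathfrak p$. This proves (1).

We claim that positive roots $\alpha,\beta$ not in a common pencil satisfy $\langle\alpha,\beta\rangle\le-\tau<-1$. Their nonzero coefficients are at least 1, so this is clear if their supports are disjoint. Otherwise $\alpha=xe_i+ye_j$ and $\beta=x'e_i+y'e_l$ with $j\ne l$ and $y,y'\ge1$. Then
$$\langle\alpha,\beta\rangle=\langle\alpha,e_i\rangle\langle\beta,e_i\rangle-(c^2+\tau)yy'\le-\tau .$$

By (1) and the claim, any two classes of walls through a given point lie in a common pencil. A root other than the $\pm e_i$ lies in only one pencil, and no three indices are pairwise opposite. So all these classes lie in one pencil. Hence any three of the normal vectors have singular Gram matrix, and by anisotropy they are linearly dependent.

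For two such normals $v\equiv e$ and $v'\equiv e'$ we have $2\langle v,v'\rangle\in\mathcal O$. Therefore $v'-2\langle v,v'\rangle v$ lies in $\Lambda$ and is congruent to the root $e'-2\langle e,e'\rangle e$. Thus the walls through the point are permuted by the reflections in them. Their angles are multiples of $\pi/m$ and $m$ is a power of 2, so (2) follows.

For (3) note that $\langle o,e_i\rangle>0$ for $i\le2d$. For opposite $i,j$ the projection of $o$ to $e_i^\perp\cap e_j^\perp$ is $o-\lambda(e_i+e_j)$ with $\lambda>0$. It has positive product with the remaining $e_l$, $l\le 2d$. Fix an open ball containing the corresponding points of $\mathbb H^n$ and the point given by $o$. By $(*)$, for almost all $\mathfrak p$ the only walls meeting this ball are the $e^\perp$ with $e\in S$. None of them meets the region where $\langle\cdot,e_i\rangle>0$ for all $i\le 2d$. So the chamber containing $o$ is as required. $\square$

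**Convention 8.** Let $V$ be the stabilizer of $X$ in $\Gamma(\mathfrak p)$. It acts cocompactly on $X$. For a facet $F$ of $X$ let $V_F$ be its stabilizer in $V$, and let $r_F$ be the reflection in $F$. Note that $V_F$ commutes with $r_F$.

By Lemma 7 and Poincaré's theorem, the $r_F$ are the Coxeter generators of a discrete group $W_X$ with fundamental domain $X$. All its finite labels are even. Hence
$$L=W_X\rtimes V$$
is a cocompact lattice in $\operatorname{Isom}(\mathbb H^n)$. We identify $W$ with a subgroup of $W_X$ by $s_i=r_{F_i}$.

The $V$-translates of $F_i$ are the *principal facets of type $i$*. Their inward normals are congruent to $e_i$, so the type is well-defined. The other facets on main walls are *secondary*, and the facets on auxiliary walls are *auxiliary*. A *cluster* is a connected component of the union of the principal facets. The facets $F_1,\dots,F_{2d}$ lie in one cluster, and every cluster is a $V$-translate of it.

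## 3. Main technical results

The two steps described in the introduction are the following.

**Theorem 9.** *Let $R_0$ be a finite index subgroup of $W$. Then no algorithm computes the rank of a given finite index subgroup of $R_0$.*

**Theorem 10.** *There exist a cocompact lattice $G\le\operatorname{Isom}(\mathbb H^n)$, torsion-free if $n$ is even, homomorphisms $\rho:G\to W$ and $\psi:G\to\mathbb Z$, a finite index subgroup $R_0\le W$, and integers $a,C\ge1$, $b\ge0$ with the following property.*

*Let $k\ge1$ and let $R\le R_0$ have finite index $s$ in $W$. Then $G_{k,R}=\rho^{-1}(R)\cap\psi^{-1}(k\mathbb Z)$ satisfies*
$$|\operatorname{rk}(G_{k,R})-k\mu(R)|\le Cs,\qquad\text{where }\ \mu(R)=a(\operatorname{rk}(R)+s-1)+bs .$$

*Proof of Theorem 1.* Take $G$ from Theorem 10. Suppose some algorithm computes the ranks of its finite index subgroups with error at most $E$. Given $R\le R_0$, find $s$ by coset enumeration and choose $k>2(Cs+E)$. Since $\rho$ and $\psi$ are fixed, we can compute generators of $G_{k,R}$. Apply the algorithm and divide its output by $k$. The nearest integer is $\mu(R)$, which determines $\operatorname{rk}(R)$. This contradicts Theorem 9. $\square$

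**Remark 11.** Informally, each cluster of $X/V$ carries one copy of $W$. We look for cyclic covers in which the number of clusters grows linearly, while everything else, apart from the secondary reflections, is generated by a bounded number of elements. Grushko's theorem then accounts for all but boundedly many generators. It is essential that the fibration vanish on the clusters. This cannot happen in dimension three, where a totally geodesic boundary component has negative Euler characteristic and obstructs fibering.

Theorem 10 rests on the following statement.

**Proposition 12.** *The prime $\mathfrak p$ can be chosen so that the following hold.*

1. *A facet adjacent to a principal facet is either auxiliary, or principal of opposite type. In the second case the dihedral angle is $\pi/m$.*
2. *There are a finite index subgroup $V_1\le V$ and an epimorphism $\psi:V_1\to\mathbb Z$ whose kernel $V_\infty$ is finitely generated, has finitely many orbits of auxiliary facets, and contains the $V$-stabilizers of all clusters and all secondary facets.*
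3. *If $n$ is even, there is a nonempty finite $L$-set $\Omega$ on which every $V_F$ is transitive and no nontrivial element of finite order has a fixed point.*

We deduce Theorem 10 now. Proposition 12 is proved in Sections 4 and 5, and Theorem 9 in Section 6.

*Proof of Theorem 10.* If $n$ is odd, let $\Omega$ be a point. Fix $\omega\in\Omega$. Put $V_k=\psi^{-1}(k\mathbb Z)$ and $L_k=W_X\rtimes V_k$, and extend $\psi$ to $L_1$ by killing $W_X$. Let $G$ and $R_0$ be the stabilizers of $\omega$ in $L_1$ and in $W$. For even $n$ the lattice $G$ is torsion-free.

Let $a$ and $b$ be the numbers of $V_1$-orbits of clusters and of secondary facets. Their stabilizers lie in $V_\infty$, so the numbers of $V_k$-orbits are $ka$ and $kb$. Define
$$\theta_k:L_k\to P_k=W^{*ka}*(\mathbb Z/2)^{kb}$$
as follows.

- If $F$ is principal of type $i$, send $r_F$ to $s_i$ in the copy of $W$ indexed by the orbit of its cluster.
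- If $F$ is secondary, send $r_F$ to the basis element of the elementary abelian factor indexed by the orbit of $F$.
- Send $V_k$ and the auxiliary reflections to 1.

This assignment is $V_k$-invariant. It respects the Coxeter relations by Proposition 12(1), because all labels are even. So $\theta_k$ is an epimorphism. Let $\pi:P_k\to W$ be the identity on each copy of $W$ and trivial on the last factor. The maps $\pi\theta_k$ are restrictions of a single retraction $\rho:L\to W$ which kills $V$.

**Lower bound.** The kernel of $\theta_k$ contains $V_{F_1}$ and is therefore transitive on $\Omega$. Hence $\theta_k(G_{k,R})=\pi^{-1}(R)$. By Kurosh's theorem this is a free product of $ka$ copies of $R$, $s$ copies of $(\mathbb Z/2)^{kb}$ and a free group of rank $(ka-1)(s-1)$. Grushko's theorem gives
$$\operatorname{rk}(G_{k,R})\ge k\mu(R)-(s-1).$$

**Upper bound.** Let $T_k$ consist of generators of $V_\infty$, an element of $V_1$ with $\psi$-value $k$, and one reflection for each $V_\infty$-orbit of auxiliary facets. Its size is bounded by a constant $C_0$ independent of $k$.

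Choose $v_1,\dots,v_{ka}\in V$ so that the clusters containing the facets $v_lF_1$ represent all $V_k$-orbits. Two principal facets of the same type in one cluster differ by an element of $V$ that stabilizes the cluster, and hence lies in $V_\infty$. Therefore $L_k$ is generated by $T_k$, the groups $v_lWv_l^{-1}$, and $kb$ secondary reflections.

The group $G_{k,R}$ is a vertex group of the connected groupoid defined by the action of $L_k$ on $\Omega\times W/R$, where $L_k$ acts on $W/R$ through $\rho$. Its rank is at most the size of any generating set of arrows. Select the following arrows.

(a) All arrows labelled by $T_k$. There are at most $C_0|\Omega|s$ of these.

(b) For each $l$, generators of the groupoid defined by the action of $v_lWv_l^{-1}$ on the orbit of $(v_l\omega,R)$. Since $R$ fixes $\omega$, this orbit projects bijectively to $W/R$, and its stabilizers are isomorphic to $R$. So $\operatorname{rk}(R)+s-1$ arrows suffice.

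(c) For each of the $kb$ secondary reflections, the $s$ arrows with that label which start in $\{\omega\}\times W/R$.

The subgroupoid they generate contains all arrows labelled by elements of $V_k$. Let $r_F$ be one of the generators $v_ls_iv_l^{-1}$ or one of the chosen secondary reflections. Over every point of $W/R$ the subgroupoid contains an arrow labelled $r_F$. Now $V_F\le V_k$ commutes with $r_F$, acts trivially on $W/R$ and is transitive on $\Omega$. So the subgroupoid contains all arrows labelled $r_F$, and hence is the whole groupoid. Thus
$$\operatorname{rk}(G_{k,R})\le k\mu(R)+C_0|\Omega|s,$$
and we put $C=C_0|\Omega|$. $\square$

## 4. Auxiliary lemmas

We first show that two main classes of walls cross in only one way.

**Lemma 13.** *Let $e=e_i$ and $e'=e_j$ with $i,j$ opposite. Suppose that $v\equiv e$ and $v'\equiv e'$ are vectors of norm 1 in $\Lambda$ with $\langle v,v'\rangle=-c$. Then some $\gamma\in\Gamma(\mathfrak p)$ takes $(e,e')$ to $(v,v')$.*

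*Proof.* We start by finding, for each prime $\mathfrak l$, an isometry $g_{\mathfrak l}$ of $\Lambda_{\mathfrak l}$ that takes $(e,e')$ to $(v,v')$, has determinant and spinor norm 1, and satisfies $(g_{\mathfrak l}-1)\Lambda_{\mathfrak l}\subseteq N\mathfrak p\Lambda_{\mathfrak l}^*$.

Suppose $\mathfrak l\nmid N\mathfrak p$. The two planes are unimodular and split off, so Witt's theorem for unimodular lattices at a non-dyadic prime applies. The determinant and spinor norm can be corrected on the orthogonal complement.

Suppose $\mathfrak l\mid N\mathfrak p$. Then $u=(v+e)/2$, $u'=(v'+e')/2$ and the remaining $e_l$ form a basis of $\Lambda_{\mathfrak l}$. Define an alternating form $\beta$ by
$$\beta(u,\cdot)=\langle v-e,\cdot\rangle,\qquad \beta(u',\cdot)=\langle v'-e',\cdot\rangle,$$
and by zero on pairs of remaining basis vectors. This is consistent because $(v,v')$ and $(e,e')$ have the same Gram matrix. Write $\beta(x,y)=2\langle Bx,y\rangle$. Then $2B\Lambda_{\mathfrak l}\subseteq N\mathfrak p\Lambda^*_{\mathfrak l}$, and $g_{\mathfrak l}=(1+B)(1-B)^{-1}$ is as required.

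Let $U$ be the orthogonal complement of $e,e'$. By Witt's theorem some $g\in SO(K^{n+1})$ takes $(e,e')$ to $(v,v')$. Its spinor norm is positive at the definite places, and so is a spinor norm from $SO(U)$ [15, 101:8]. We may therefore assume that it is 1. We may also take $g_{\mathfrak l}=g$ for almost all $\mathfrak l$.

The elements $g^{-1}g_{\mathfrak l}$ lie in the local spinor kernels of $U$. By strong approximation [15, 104:4] there is $f$ in the spinor kernel of $U$ such that $\gamma=gf$ preserves $\Lambda$ and satisfies all the congruences. Having spinor norm 1, it preserves $\mathbb H^n$. $\square$

We will need many hyperplanes which miss infinitely many walls at once. They come from the next lemma, which is the reason for requiring large residue fields.

**Convention 14.** Let $\mathfrak p_1,\mathfrak p_2,\dots$ be distinct primes satisfying Lemma 7, and let $g_j\in\Gamma$. The *$j$-walls* are the $g_j$-translates of the walls defined by $\mathfrak p_j$, with the same classes. We fix a non-principal ultrafilter on $\mathbb N$, and "for most $j$" refers to it.

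**Lemma 15.** *There are a subset $S_\infty\subseteq S$, vectors $v_e\in\Lambda$ for $e\in S_\infty$, and a dense set of rational hyperplanes, called generic, with the following properties.*

1. *The $v_e$ span a subspace of dimension at most $2d$. For most $j$ each $v_e^\perp$ is a $j$-wall of class $e$.*
2. *Given a compact set, for most $j$ every $j$-wall that meets it is one of the $v_e^\perp$.*
3. *Given a generic hyperplane $H$, for most $j$ the following holds: if $H$ meets a $j$-wall of class $e$, then $e\in S_\infty$ and $H$ meets $v_e^\perp$.*

*Proof.* For $e\in S$ let $A_e$ be the set of $h\in\Lambda$ for which there is $t_e(h)\in K$ with
$$\langle h,g_je\rangle-t_e(h)\in N\mathfrak p_j\quad\text{for most }j .$$
A nonzero element of $K$ lies in only finitely many $N\mathfrak p_j$. Hence $t_e(h)$ is unique, $A_e$ is an $\mathcal O$-submodule, and $t_e$ is linear.

Put $S_\infty=\{e: A_e=\Lambda\}$. For $e\in S_\infty$ write $t_e=\langle\cdot,v_e\rangle$. Then for most $j$
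$$v_e-g_je\in N\mathfrak p_j\Lambda^*\subseteq\mathfrak p_j\Lambda .$$
Thus $v_e\in\Lambda$. The number $\langle v_e,v_e\rangle-1$ and all minors of size $2d+1$ formed from the $v_e$ lie in most $\mathfrak p_j$, so they vanish. This proves (1).

If a fixed vector is congruent to $g_je$ for most $j$, then $e\in S_\infty$ and the vector is $v_e$. Together with $(*)$ this proves (2).

Suppose that $h^\perp$ meets a $j$-wall $w_j^\perp$, with $w_j$ congruent to $g_je$, for most $j$. By $(*)$ the product $\langle h,w_j\rangle$ is constant for most $j$. So $h\in A_e$ and this constant is $t_e(h)$. If $e\in S_\infty$, it follows that $\langle h,v_e\rangle=\langle h,w_j\rangle$, and hence $h^\perp$ meets $v_e^\perp$. Therefore (3) holds whenever $h$ lies in none of the proper submodules $A_e$.

Each proper $A_e$ lies in a maximal submodule, whose index exceeds $|S|$ by Convention 5. These maximal submodules cannot cover $\Lambda$. Their complement thus contains a coset of a finite index subgroup of $\Lambda$, and the directions in such a coset are dense in real projective space. $\square$

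A *cell* is a nonempty subset $\sigma\subseteq\mathbb H^n$ defined by prescribing the sign ($+$, $-$ or $0$) of each $\langle\cdot,v_e\rangle$. Let $\partial\sigma$ be the set of ideal points with the same signs.

*Each $\partial\sigma$ is nonempty and connected.* Indeed, in the Klein model the signs depend only on an orthogonal projection $\mathbb R^n\to\mathbb R^{2d}$. So $\partial\sigma$ is the preimage in $S^{n-1}$ of a nonempty convex subset of the closed unit ball. The fibers are nonempty and connected because $n\ge2d+2$.

Call a hyperplane *clear* if it meets no main wall. If $\mathcal H\subset\Lambda$ is a finite set of vectors of positive norm, an *$\mathcal H$-hyperplane* is one of the form $(gh)^\perp$ with $g\in\Gamma$ and $h\in\mathcal H$. A hyperplane *cuts* a geodesic segment if it meets the segment and its orthogonal projection to the line through the segment lies in the interior of the segment.

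**Lemma 16.** *There are finite sets $\mathcal H_0\subseteq\mathcal H_1$ and $\mathcal H_2$ and constants $D_0,D$ such that, for all but finitely many $\mathfrak p$, the following hold.*

1. *Every interior point of $X$ is within distance $D_0$ of an $\mathcal H_0$-hyperplane lying in the interior of $X$.*
2. *For every facet $F$ of $X$, two $\mathcal H_0$-hyperplanes meet the wall of $F$ in distinct subspaces of codimension two, both lying in the relative interior of $F$. If $F$ is auxiliary, these hyperplanes are clear.*
3. *Any two $\mathcal H_0$-hyperplanes in the interior of $X$ at distance at most $2D_0+1$ are joined by a chain of $\mathcal H_1$-hyperplanes in the interior of $X$, with consecutive members crossing.*
4. *Every segment of length $D$ in a clear $\mathcal H_1$-hyperplane is cut by a clear $\mathcal H_2$-hyperplane.*

*Proof.* We choose $\mathcal H_0,D_0$ first, then $\mathcal H_1$, then $\mathcal H_2,D$. Enumerate the vectors of positive norm in $\Lambda$. Suppose one of the choices is impossible. Then for each large $j$ the corresponding assertion fails for the first $j$ vectors and the constant $j$, with a prime $\mathfrak p_j$ different from the earlier ones.

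Move the counterexample by some $g_j\in\Gamma$ into a fixed compact region, and apply Lemma 15. In each case we find finitely many fixed generic hyperplanes that satisfy the assertion for most $j$. This is a contradiction.

(1) For most $j$ the given point $x_j$ lies in a fixed open cell $\sigma$. A small sphere in $\partial\sigma$, slightly perturbed, bounds a generic hyperplane $H\subset\sigma$. For most $j$ no $j$-wall meets $H$ or the segment from $x_j$ to a fixed point of $H$. So $H$ lies in the interior of the chamber of $x_j$, at bounded distance from $x_j$.

(2) Take $x_j$ in the relative interior of the facet. For most $j$ it lies in a fixed cell $\sigma$ that is open in some $v_e^\perp$. Perturb two small disjoint spheres centered at points of $\partial\sigma$. This gives generic hyperplanes that cross $v_e^\perp$ inside $\sigma$ and meet no other $v_{e'}^\perp$. For most $j$ they meet only $j$-walls of class $\pm e$. Walls of this class are pairwise disjoint, so as in (1) the two intersections lie in the relative interior of the facet.

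(3) By $(*)$ the two given hyperplanes are independent of $j$ for most $j$. They lie in one open cell $\sigma$, and their spheres at infinity lie in the connected open set $\partial\sigma$. Join these spheres by a path in $\partial\sigma$, and place along it a chain of small spheres in which consecutive members cross transversally. Perturb the corresponding hyperplanes to be generic. For most $j$ they meet no $j$-wall.

(4) For most $j$ the given hyperplane is a fixed $H$. The segments have length $j$ and start in a compact set, so they converge along the ultrafilter to a ray in $H$. Since $H$ is clear, the endpoint of the ray is not on the sphere at infinity of any main $v_e^\perp$. Take a hyperplane orthogonal to the ray far out, and perturb it to be generic. It misses the main $v_e^\perp$. For most $j$ it is therefore clear, and it cuts the given segment. $\square$

**Convention 17.** From now on fix $\mathfrak p$ satisfying Lemmas 7 and 16 and the following condition:

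*If $h,h'\in\Gamma\mathcal H_2$, $\gamma\in\Gamma(\mathfrak p)$, and both $h'^\perp$ and $\gamma h'^\perp$ are within distance $D+1$ of $h^\perp$, then $\langle h,\gamma h'\rangle=\langle h,h'\rangle$.*

The two products are congruent modulo $N\mathfrak p$, so by $(*)$ this excludes only finitely many primes. The condition has two consequences.

(i) If $\gamma h^\perp$ is within $D+1$ of $h^\perp$, then $\gamma h=h$.

(ii) If $h^\perp$ and $h'^\perp$ are disjoint and within $D+1$ of each other, then no $\Gamma(\mathfrak p)$-translate of one meets the other.

The clear $\mathcal H_2$-hyperplanes form a locally finite family with finitely many $\Gamma(\mathfrak p)$-orbits. Consider the right-angled Coxeter group generated by these orbits, where two orbits commute if they have crossing representatives. A path in general position spells a word by listing the orbits it crosses. A small loop around a stratum of codimension two spells a product of commuting involutions, each occurring an even number of times. So the element spelled depends only on the endpoints.

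Reading paths from a base-point to its translates, we obtain a homomorphism $\kappa$ from $\Gamma(\mathfrak p)$ to this Coxeter group. For any point $x$ off the family, a path from $x$ to $\gamma x$ spells a conjugate of $\kappa(\gamma)$.

**Lemma 18.** *If $1\ne\gamma\in\Gamma(\mathfrak p)$ and the axis $\ell$ of $\gamma$ lies in a clear $\mathcal H_1$-hyperplane, then $\kappa(\gamma)\neq1$.*

*Proof.* Passing to a power, assume that $\gamma$ has translation length greater than $D$. By (i), $\gamma$ preserves both sides of every $\mathcal H_2$-hyperplane containing $\ell$. Take a point $x\in\ell$ in general position and perturb it off these hyperplanes. We see that a conjugate of $\kappa(\gamma)$ is spelled by the clear $\mathcal H_2$-hyperplanes crossing $[x,\gamma x]$ transversally, in their order along $\ell$. This word is nonempty by Lemma 16(4).

Suppose it represents 1. Then it has a subword $tut$ in which every letter of $u$ differs from the letter $t$ and commutes with it. Let $H,H'$ be the hyperplanes giving the two letters $t$. By (i) they are more than $D+1$ apart.

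Let $y$ be the forward endpoint of the closure of the projection of $H$ to $\ell$. If $H$ meets $\ell$ at an angle $\alpha\le\pi/2$, then $\sinh\operatorname{dist}(y,H)=\cos\alpha$. Hence $\operatorname{dist}(y,H)<1$.

Some clear $\mathcal H_2$-hyperplane $H''$ cuts the segment of length $D$ that starts at $y$ and runs forward along $\ell$. It is disjoint from $H$, since their projections to $\ell$ are disjoint, and it is within $D+1$ of $H$. It crosses $\ell$ strictly between $H$ and $H'$, so it gives a letter of $u$. By (ii) this letter does not commute with $t$, a contradiction. $\square$

## 5. Proof of Proposition 12

**Part 1.** Let $F$ be principal with inward normal $v\equiv e_i$. Let $F'$ be an adjacent facet on a main wall, with inward normal $v'\equiv\pm e_j$. By Lemma 7(1) the indices are opposite and $\langle v,v'\rangle=\mp c$. The dihedral angle is not obtuse, so $v'\equiv e_j$ and the angle is $\pi/m$.

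By Lemma 13 some $\gamma\in\Gamma(\mathfrak p)$ takes $(e_i,e_j)$ to $(v,v')$. By Lemma 7(2) every wall meeting $v^\perp\cap v'^\perp$ contains it. So only one chamber adjoins this subspace in the sector with inward normals $v,v'$. Both $X$ and $\gamma X$ do, whence $\gamma\in V$ and $F'=\gamma F_j$ is principal.

**Part 2.** Form the graph whose vertices are the $\mathcal H_1$-hyperplanes in the interior of $X$, with an edge for each crossing pair. Since $X$ is convex, Lemma 16(1) and (3) show that all the $\mathcal H_0$-hyperplanes among them lie in one component $\mathcal N$. This component is $V$-invariant, and $\mathcal N/V$ is finite.

Consider the following subspaces of $\mathbb H^n$:

- the vertices of $\mathcal N$;
- the intersections of adjacent vertices;
- all subspaces of auxiliary facets that arise as in Lemma 16(2).

They form finitely many $V$-orbits. The stabilizer in $V$ of each one acts on it freely and cocompactly. Each lies in a clear $\mathcal H_1$-hyperplane, so by Lemma 18 the map $\kappa$ is injective on its stabilizer. Apply Lemma 4 to these stabilizers to obtain $V_1$ and $\psi$.

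Then $\psi$ is nonzero on the $V_1$-stabilizer of every vertex and edge of $\mathcal N$ and of every auxiliary facet. Hence each $V_1$-orbit of these objects splits into finitely many $V_\infty$-orbits. In particular $V_\infty$ acts on the connected graph $\mathcal N$ with finite quotient. Its vertex stabilizers are finitely generated by Lemma 4, so $V_\infty$ is finitely generated.

Finally, suppose $\gamma\in V$ stabilizes a cluster or a secondary facet, and let $x$ be a point of it. Then $x$ is joined to $\gamma x$ by a path inside the main walls. This path meets no clear hyperplane, so $\kappa(\gamma)=1$ and $\gamma\in V_\infty$.

**Part 3.** Let $n$ be even, and let $F$ be a facet with inward normal $v$. The group $V_F\le SO(v^\perp)$ acts cocompactly on $F$ and so is finitely generated. By Lemma 16(2) it contains arithmetic subgroups of the special orthogonal groups of two distinct hyperplanes of $v^\perp$. At each place the Lie algebras of these two groups generate $\mathfrak{so}(v^\perp)$. By Borel's density theorem, $V_F$ is therefore Zariski dense in the restriction of scalars of $SO(v^\perp)$ from $K$ to $\mathbb Q$.

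The kernel of the spinor norm has finite index in $V_F$ and lifts to the spin group. By strong approximation [17], a finitely generated Zariski dense group of rational points of a simply connected semisimple $\mathbb Q$-group maps onto the group of $\mathbb F_p$-points for almost all $p$. Hence for almost all primes $\mathfrak l$ the reduction of $V_F$ contains the spinor kernel $O'(\bar v^\perp)$, where bars denote reduction to $\bar\Lambda=\Lambda/\mathfrak l\Lambda$. There are finitely many $V$-orbits of facets, so this holds for all $F$ simultaneously.

Let $\delta$ be the determinant of the form. Each of $(-1)^{n/2}\delta$ and $c^2-1$ is negative at some real place, and so is not a square in $K$. By Chebotarev's theorem we can choose an arbitrarily large $\mathfrak l\nmid N$ modulo which both are non-squares. Then each $\bar v^\perp$ has Witt index $n/2-1$. Also, the normals of adjacent facets span an anisotropic plane in $\bar\Lambda$. Indeed, by Lemma 7 their Gram determinant is $1-c^2$ times one of finitely many squares.

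The group $L$ preserves $\Lambda_{\mathfrak l}$. Let $\Omega$ be the set of maximal totally isotropic subspaces of $\bar\Lambda$. These have dimension $n/2$.

Since $V$ is torsion-free, Lemma 7(2) shows that a nontrivial element of finite order in $L$ is conjugate to some $r_F$ or to a rotation about the intersection of two facets. Its order is a power of 2. Its reduction fixes $E^\perp$ pointwise and has no nonzero fixed vector in $E$, where $E$ is an anisotropic line or plane. An invariant $Y\in\Omega$ would satisfy
$$Y=(Y\cap E)\oplus(Y\cap E^\perp)\subseteq E^\perp .$$
This is impossible, because $E^\perp$ lies in some $\bar v^\perp$.

It remains to show that $O'(\bar v^\perp)$ is transitive on $\Omega$. Let $Y,Y'\in\Omega$. The functional $\langle\cdot,\bar v\rangle$ is nonzero on both, so some linear isomorphism $Y\to Y'$ preserves it. By Witt's theorem this extends to an isometry fixing $\bar v$. Thus $O(\bar v^\perp)$ is transitive.

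Put $Y_0=Y\cap\bar v^\perp$ and write $\bar v^\perp=(Y_0\oplus Y_0')\perp E_0$, where $Y_0'$ is totally isotropic and $E_0$ is an anisotropic plane. Then $Y$ is spanned by $Y_0$ and $\bar v+w$ for some $w\in E_0$. The stabilizer of $Y$ contains $GL(Y_0)$, which realizes both spinor norms. It also contains the reflection of $E_0$ fixing $w$. So it meets every coset of $O'(\bar v^\perp)$ in $O(\bar v^\perp)$, and $O'(\bar v^\perp)$ is transitive. This proves Proposition 12. $\square$

## 6. Proof of Theorem 9

We need a version of the Rips construction [16] in which the building does not depend on the input.

**Lemma 19.** *From a finite presentation of a group $P$ one can compute a presentation of a uniform lattice $\Delta\le\operatorname{Aut}(I_{2m,d})$ and an epimorphism $\Delta\to P$ whose kernel has rank at most $2d$.*

*Proof.* First construct a finite simplicial 2-complex $Z$ with $\pi_1Z=P$ whose vertex degrees are bounded by a universal constant. To do so, pass to a presentation with relators of length at most three, say $r$ of them. Represent the generators by a basis of loops in a graph $B$ of degree at most three, each loop running at most twice over any edge. Attach the $i$-th relator disc to $B\times[0,r]$ along $B\times\{i\}$, and triangulate with bounded degrees. Constants implied by $O(\cdot)$ below are universal.

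Define a graph $\Theta$ on the vertices of $Z$, with edges of two colors. Replace each edge of $Z$ by a *bundle* of eight parallel *full edges* of each color. Then add *half-edges*, that is, loops $z=z^{-1}$ with a single end, until each vertex has exactly $d$ ends of each color. A *corner* is an unordered pair of ends of different colors at one vertex. We use two kinds of paths with alternating colors.

- A *round path* is closed, has length $2m$ and has $2m$ distinct corners. It is itself a relator.
- A *mirror path* has the form $zpz'$, where $z,z'$ are half-edges, and has $l$ distinct corners, where $l\mid m$. Its relator is $(zpz'p^{-1})^{m/l}$, of length $2m$.

Suppose a family of such paths uses every corner exactly once. Attach to $\Theta$ a regular right-angled hyperbolic $2m$-gon along each round path. Along each mirror path attach a sector of such a polygon, bounded by two mirrors through midpoints of sides. In the resulting orbihedron every vertex of $\Theta$ has link $K_{d,d}$. The orbihedron is negatively curved, hence developable [6, Chapter III.$\mathcal C$], and its universal cover is $I_{2m,d}$. Its fundamental group $\Delta$ acts freely on vertices with finitely many orbits, and so is a uniform lattice.

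We now choose the family. The letters $w,w',w''$ stand for strings of at least two half-edges at a single vertex, to be filled in later.

(R1) For each ordered pair $(u,v)$ of adjacent vertices and each half-edge $z$ at $u$, take a mirror path $zxw$ with $m$ corners, where $x$ lies in the bundle from $u$ to $v$. Use each $x$ for at most $d/8$ half-edges at $u$.

(R2) For each such $(u,v)$ and all edges $x$ of the first color and $y$ of the second color in that bundle, take a round path $x^{-1}yw$.

(R3) For each triangle of $Z$ take a round path $xwx'w'x''w''$, where $x,x',x''$ are edges of the first color over its three sides.

(R4) For each corner between two full edges that is not used in (R2), take a mirror path $zxyw$ with $m$ corners, where $xy$ passes through that corner. The half-edge $z$ is also to be filled in.

The corners prescribed so far are distinct. We declare them used, and fill in the remaining half-edges one at a time, each string from left to right.

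These paths traverse each full edge at most $d/4+O(1)$ times, and they have $O(dm)$ corners at each vertex. Hence at any stage only $O(m)$ half-edges at a vertex lie in $d/4$ or more used corners. We never select one of these. Consequently every end lies in at most $d/4+O(1)$ used corners.

A position to be filled has at most two neighbors already in place, and they are distinct ends. So at least $d/2-O(m)$ half-edges of the required color may be selected without repeating a corner. Since $d=m^2/4$, this number is positive for large $m$. This is the condition on $m$ in Convention 5.

Every passage through a full edge $x$ uses one corner at each of its ends. So its two ends lie in equally many unused corners, all formed with half-edges. Pair these up into mirror paths $zxz'$. Make each remaining corner a mirror path $zz'$. Now every corner is used exactly once.

In the fundamental groupoid of the orbihedron, let $A_u$ be the group generated by the half-edges at $u$. By (R2), $x^{-1}y\in A_v$ for any two edges $x,y$ in the bundle from $u$ to $v$. Together with (R1) this gives $x^{-1}A_ux\subseteq A_v$ for every such $x$. By symmetry, equality holds. Thus $A_u$ is normal in $\Delta$, taken with base-point $u$, and $\operatorname{rk}(A_u)\le2d$.

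The quotient $\Delta/A_u$ is obtained by killing all half-edges. The mirror relators become trivial, (R2) identifies the edges of each bundle, and (R3) fills in the triangles of $Z$. Hence $\Delta/A_u\cong P$. $\square$

*Proof of Theorem 9.* Given a finitely presented group $Q$, apply Lemma 19 to $P=Q*\mathbb Z$. By Theorem 3 some subgroup $\Delta'\le\Delta$ of finite index $j$ is isomorphic to a finite index subgroup of $R_0$. We can find the two subgroups and an isomorphism by enumeration.

Put $t=(2d+1)j+1$. Let $\Delta_t$ be the preimage of $t\mathbb Z$ under $\Delta\to Q*\mathbb Z\to\mathbb Z$. Compute the subgroup $R\le R_0$ corresponding to $\Delta'\cap\Delta_t$. It is isomorphic to a subgroup of index at most $j$ in $\Delta_t$.

If $Q=1$, then $\operatorname{rk}(\Delta_t)\le2d+1$, and Schreier's formula gives $\operatorname{rk}(R)\le2dj+1$. If $Q\ne1$, then $\Delta_t$ maps onto $Q^{*t}*\mathbb Z$, which has rank at least $t+1$ by Grushko's theorem. In that case
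$$\operatorname{rk}(R)\ge t+1-j=2dj+2 .$$
An algorithm computing $\operatorname{rk}(R)$ would therefore decide whether $Q$ is trivial, contrary to the Adian–Rabin theorem. $\square$
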